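\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Q{\mathbb Q}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{An $h$-principle for the hard sphere gas}
\author{Claude}
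\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the macroscopic limits of the motions of $N$ hard spheres whose volume fraction and collisional stress tend to zero. The only constraints are the local conservation of mass, the local conservation of momentum up to a nonnegative defect, and the total energy. In particular, every weak solution of the compressible Euler system for a monatomic gas is a limit of exact hard sphere motions with suitably chosen initial data, in every dilute scaling. A Baire typical sequence of initial data approaches, along subsequences, all the continuous evolutions allowed by these constraints.
\end{abstract}
\maketitle

\noindent{\sc MSC (2020): 82C40 - 82C22 - 35Q31 - 35Q20 - 37C83 - 54E52.}

\section{Introduction}

Hilbert's sixth problem asks for a passage from the motion of atoms to the equations of continua. For hard spheres with random initial data, Lanford \cite{La} derived the Boltzmann equation for a short time (see also \cite{CIP,GST}). Deng, Hani and Ma \cite{DHM1,DHM2} extended this to the lifespan of a regular solution, and reached smooth solutions of the compressible Euler equations by letting the collision rate diverge slowly. Smooth Euler flows had been obtained earlier from a Hamiltonian dynamics with noise \cite{OVY}. Outside the smooth regime the continuum equations are much less predictive. Convex integration produces infinitely many entropy solutions with the same initial datum, both for the isentropic Euler system \cite{DS10,CDK} and for the full one \cite{FKKM}, and there is no accepted criterion for choosing among them.

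The most basic test of physical relevance is whether a solution can be produced by particles at all. One is thus led to ask \emph{which macroscopic evolutions are limits of exact hard sphere motions}. We answer this question on the torus $\T^d=\R^d/\Z^d$, $d\ge2$. We work on the time interval $[0,1]$, to which any bounded interval reduces by rescaling the velocities.

Consider $N$ spheres of diameter $\eps$, with centres $x_i$ and velocities $v_i$. They move freely until $x_i-x_j=\eps\omega$ for a unit vector $\omega$, and then their velocities become
\begin{equation}\label{law}
v_i'=v_i-\big((v_i-v_j)\cdot\omega\big)\omega,\qquad v_j'=v_j+\big((v_i-v_j)\cdot\omega\big)\omega .
\end{equation}
The empirical measure, the energy and the collisional transfer of such a motion are
$$
\mu_t:=\frac1N\sum_{i=1}^N\delta_{(x_i(t),v_i(t))},\qquad \cE:=\frac1{2N}\sum_{i=1}^N|v_i|^2,\qquad \cT:=\frac\eps N\sum_{i=1}^N\Var_{[0,1]}(v_i).
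$$
The quantity $\cT$ measures the stress transmitted across the spheres during collisions. At equilibrium it is of the order of the volume fraction $N\eps^d$.

Let $f=(f_t)_{t\in[0,1]}$ be a Borel curve of probability measures on $\T^d\times\R^d$. We write $\langle\psi\rangle_f:=\int\psi(v)f_t(\cdot,dv)$ for its velocity moments. Following the terminology of \cite{DS10}, we call $f$ a \emph{subsolution with energy $E$} if there is a measurable family $R_t$ of measures on $\T^d$, with values in the positive semidefinite symmetric matrices, such that
\begin{equation}\label{sub}
\left\{\begin{array}{l}
\partial_t\langle1\rangle_f+\diver\langle v\rangle_f=0\\[2pt]
\partial_t\langle v\rangle_f+\diver\big(\langle v\otimes v\rangle_f+R\big)=0
\end{array}\right.\qquad\text{in }\mathcal D'((0,1)\times\T^d)
\end{equation}
and
\begin{equation}\label{energy}
\int|v|^2\,df_t+\tr R_t(\T^d)=2E\qquad\text{for a.e. }t.
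\end{equation}
Requiring only ``$\le$'' in \eqref{energy} gives the same notion, because a spatially constant multiple of the identity can be added to $R_t$. The following theorem is the main result of the paper.

\begin{theorem}\label{t_main}
Let $d\ge2$ and let $\eps_N>0$ satisfy $N\eps_N^d\to0$. The following are equivalent.
\begin{enumerate}[(a)]
\item The curve $f$ is a subsolution with energy $E$.
\item For every large $N$ there is a motion of $N$ spheres of diameter $\eps_N$, and these motions satisfy $\cE^N\to E$, $\cT^N\to0$ and $\mu^N_t\rightharpoonup f_t$ for a.e. $t$.
\end{enumerate}
If (a) holds, there are nonempty open sets $\mathcal O_N$ of initial data such that (b) holds for every choice of data in $\mathcal O_N$. The convergence then takes place at every continuity point of $f$, and it is uniform on $[0,1]$ if $f$ is continuous. If $N\eps_N\to0$, the condition $\cT^N\to0$ in (b) holds automatically.
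\end{theorem}

The theorem covers the Boltzmann--Grad scaling $N\eps^{d-1}=1$. It also covers the whole dilute hydrodynamic range, where $N\eps^{d-1}\to\infty$ and the volume fraction vanishes as slowly as one likes. To state the consequence for fluids, recall the Euler system of a monatomic gas:
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t\rho+\diver(\rho u)=0\\
\partial_t(\rho u)+\diver(\rho u\otimes u)+\nabla(\rho\theta)=0\\
\partial_t\mathsf e+\diver\big((\mathsf e+\rho\theta)u\big)=0,
\end{array}\right.\qquad \mathsf e:=\tfrac12\rho|u|^2+\tfrac d2\rho\theta .
\end{equation}
Let $M_{u,\theta}$ be the Gaussian measure on $\R^d$ with mean $u$ and covariance $\theta\Id$.

\begin{corollary}\label{c_euler}
Let $N\eps_N^d\to0$. Let $(\rho,u,\theta)$ be any distributional solution of \eqref{euler} on $(0,1)\times\T^d$ with $\rho,\theta\ge0$ and total mass one. Then there are hard sphere motions such that, for a.e. $t$,
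$$
\mu_t^N\rightharpoonup\rho\, M_{u,\theta}\,dx,\qquad
\frac1N\sum_{i=1}^N\Big(1,v_i,\frac{|v_i|^2}2\Big)\delta_{x_i}\rightharpoonup(\rho,\rho u,\mathsf e)\,dx .
$$
\end{corollary}

Thus solutions with shocks, convex integration solutions and solutions with decreasing entropy are all limits of Newtonian motions. None of them is excluded by asking that the limit be in local equilibrium.

There are many other subsolutions. For data with finite energy and entropy, Lions and Masmoudi \cite{LM} showed that the renormalized solutions of the Boltzmann equation constructed by DiPerna and Lions \cite{DL} satisfy \eqref{sub}--\eqref{energy}. These solutions are therefore Boltzmann--Grad limits of hard sphere motions on every bounded time interval. If $(u,p)$ is a continuous weak solution of the incompressible Euler equations, such as those of \cite{Is}, then $M_{u,p+c(t)}\,dx$ is a subsolution for a suitable function $c$. In that case the dissipated kinetic energy reappears as heat.

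Our second theorem shows that this flexibility is typical in the sense of Baire. Fix $\eps_N$ with $N\eps_N^d\to0$, and a probability measure $f_0$ with $E:=\frac12\int|v|^2df_0<\infty$. Let $\Omega_N$ be the closure of the set of states $(x_i,v_i)_{i\le N}$ in which no two spheres touch or overlap. We identify a state with its empirical measure. Fix $N_*$ such that $\Omega_N\ne\emptyset$ for all $N\ge N_*$, and set
$$
\mathcal X:=\big\{(Z_N)_{N\ge N_*}\ :\ Z_N\in\Omega_N,\ W_2(Z_N,f_0)\to0\big\},
$$
where $W_2$ is the quadratic Wasserstein distance. The space $\mathcal X$ is complete for the metric $\sup_NW_2(Z_N,Z_N')$.

\begin{theorem}\label{t_baire}
For a residual set of sequences in $\mathcal X$, every $Z_N$ generates a hard sphere motion, and every continuous subsolution with energy $E$ and initial value $f_0$ is the uniform limit of a subsequence of $(\mu^N)$. In particular, if there are two such subsolutions, the sequences for which $(\mu^N)$ converges form a meagre set.
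\end{theorem}

This applies even to the equilibrium $f_0=M_{0,1}\,dx$. Indeed, every continuous curve of spatially homogeneous centred Gaussians with constant energy is a subsolution.

These results do not give a law of large numbers. The sets $\mathcal O_N$ are built for a given $f$, and we prove no lower bound on their probability. The derivation of \eqref{euler} from random data after shocks form is therefore not addressed. What is new is the range of the evolutions and of the scalings. To our knowledge, the closest earlier results are \cite{La,DHM1,DHM2}, their time reversals, and the large deviation principle of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. The last of these realizes a class of atypical regular curves, with their exact exponential cost, for a short time in the Boltzmann--Grad scaling. Theorem~\ref{t_main} requires neither regularity nor short time, and its condition is also necessary.

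Several ingredients have a history. Exact billiard motions with prescribed behaviour were designed in \cite{FT,BI}. Point particles with freely chosen conservative collisions, and their approximation by true billiards, are studied in \cite{FKM}. The description of a hard sphere motion by a divergence-free positive tensor carried by a graph is due to Serre \cite{Se}. We also use lattice gases \cite{HPP} and discrete velocity models without spurious invariants \cite{BC}. The placement of an abelian covering of a graph in space comes from the theory of crystal lattices \cite{KS}. For the Navier--Stokes equations, an approximation result is turned into a statement of Baire category in \cite{CDS}.

\section{The approximation proposition and proof of the main theorems}

Both theorems rest on Proposition~\ref{p_approx} below, whose proof has three parts. We first approximate a subsolution by a network of colliding points on a lattice. This network has many unwanted crossings, and its cycles prevent us from moving the collisions independently. We therefore replace it by a large piece of an amenable covering, where the crossings can be removed and the points can be given a positive diameter. Finally, we replace each point by a lattice cloud of up to $c\eps^{-d}$ spheres. Near a collision the outgoing clouds must pass through the incoming ones. The identity \eqref{perp} ensures that they do so with grazing contacts only.

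\subsection{Notation and definitions}

We always assume $\eps<1/4$. A \emph{hard sphere motion} is a family of continuous, piecewise affine paths $x_i:[0,1]\to\T^d$, with right-continuous velocities $v_i$, that has the following properties.
\begin{itemize}
\item For $i\ne j$ we have $\dist(x_i,x_j)\ge\eps$ at all times.
\item Contacts, that is, cases of equality, occur at finitely many times, all in $(0,1)$. No sphere touches two others at once.
\item At a contact the velocities change according to \eqref{law}. They do not change otherwise.
\end{itemize}
A contact with $(v_i-v_j)\cdot\omega=0$ is \emph{grazing}, and has no effect. A motion is determined by its initial state, and such states are called \emph{regular}. The regular states form an open set by Lemma~\ref{l_stab}. By Alexander's theorem \cite{Al} (see also \cite[Chapter 4]{CIP}), Lebesgue almost every state without overlaps is regular. We use this fact only for Theorem~\ref{t_baire}.

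Weak convergence of probability measures on $\T^d\times\R^d$ is metrized by the norm
$$
\|\nu\|_*:=\sup\Big\{\int\varphi\,d\nu\ :\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\Big\}.
$$
Continuity and uniform convergence of curves refer to this norm.

\subsection{Regularization and the approximation proposition}

Fix a probability density $\chi\in C_c^\infty((0,1)\times B_1)$. Let $f$ be a subsolution with energy $E$, let $\delta\in(0,1)$ and put $\kappa:=1-\delta$. For $t\in[0,1]$ define $f^\delta_t$ by
$$
\int\varphi\,df_t^\delta:=\iint\chi(s,y)\int\varphi(x+\delta y,\kappa v)\,df_{\kappa t+\delta s}(x,v)\,ds\,dy .
$$
Let $R^\delta$ be $\kappa^2$ times the same average of $R$. Then $R^\delta$ is smooth and positive semidefinite, and $(f^\delta,R^\delta)$ satisfies \eqref{sub}--\eqref{energy} with energy $E_\delta:=\kappa^2E$. For every Borel function $\psi$ of at most quadratic growth, the moment $\langle\psi\rangle_{f^\delta}$ is smooth on $[0,1]\times\T^d$, and
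\begin{equation}\label{C1}
\|\langle\psi\rangle_{f^\delta}\|_{C^1}\le C_\delta\int_0^1\!\!\int|\psi(\kappa v)|\,df_t\,dt .
\end{equation}
Moreover,
\begin{equation}\label{moll}
\|f^\delta_t-f_t\|_*\le\delta\big(1+\sqrt{2E}\big)+\frac C\delta\int_{[0,1]\cap[t-\delta,t+\delta]}\|f_{t'}-f_t\|_*\,dt'.
\end{equation}
As $\delta\to0$, the right-hand side tends to zero for a.e. $t$, by the Lebesgue differentiation theorem for maps into a separable metric space. It also tends to zero at each continuity point of $f$, and uniformly if $f$ is continuous.

\begin{prop}[Approximation Proposition]\label{p_approx}
Let $f$ be a subsolution with energy $E$ and let $\delta,\eta\in(0,1)$. There are $N_0$ and $c_0>0$ with the following property. Whenever $N\ge N_0$ and $N\eps^d\le c_0$, there is a nonempty open set of regular states of $N$ spheres of diameter $\eps$ whose motions satisfy
\begin{equation}\label{goal}
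\sup_{t\in[0,1]}\|\mu_t-f_t^\delta\|_*\le 6\eta,\qquad|\cE-E_\delta|\le2\eta,\qquad\cT\le\eta .
\end{equation}
\end{prop}

\subsection{Proof of Theorem~\ref{t_main}}

\emph{Step 1. Sufficiency of (a).} Apply Proposition~\ref{p_approx} with $\delta=\eta=1/k$, $k\ge2$. Since $N\eps_N^d\to0$, its hypotheses hold for all $N\ge N_k$, where $N_k$ can be taken strictly increasing. For $N_k\le N<N_{k+1}$ let $\mathcal O_N$ be the resulting open set. Statement (b) and the additional claims on convergence follow from \eqref{moll} and \eqref{goal}.

\medskip
\emph{Step 2. Necessity of (a).} Assume (b). Each $\mu^N$ solves the first equation in \eqref{sub}. The energy bound makes $|v|$ uniformly integrable, so this equation passes to the limit.

Let $\phi\in C_c^\infty((0,1)\times\T^d;\R^d)$. At a collision between spheres $i$ and $j$, the quantity $\int\phi\cdot v\,d\mu^N_t$ jumps by $N^{-1}(\phi(t,x_i)-\phi(t,x_j))\cdot(v_i'-v_i)$. Hence
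$$
\Big|\int_0^1\!\!\int\big(\partial_t\phi\cdot v+\nabla\phi:v\otimes v\big)\,d\mu^N_t\,dt\Big|\le\|\nabla\phi\|_{C^0}\,\cT^N\to0 .
$$
Along a subsequence, $\langle v\otimes v\rangle_{\mu^N}\,dt$ converges weakly to a positive semidefinite matrix-valued measure on $[0,1]\times\T^d$. The time marginal of its trace is $2E\,dt$. It therefore has the form $\Sigma_t\,dt$, with $\tr\Sigma_t(\T^d)=2E$. By lower semicontinuity, $R_t:=\Sigma_t-\langle v\otimes v\rangle_f$ is positive semidefinite for a.e. $t$. This proves \eqref{sub} and \eqref{energy}.

The last sentence of the theorem follows from Lemma~\ref{l_transfer}. \qed

\subsection{Proof of Corollary~\ref{c_euler} and Theorem~\ref{t_baire}}

For a solution of \eqref{euler}, the total energy $E=\int\mathsf e\,dx$ is constant for a.e. $t$. Hence $f_t=\rho M_{u,\theta}\,dx$ is a subsolution with $R=0$. For the motions given by Theorem~\ref{t_main} and a.e. $t$, we have both $\mu^N_t\rightharpoonup f_t$ and $\int|v|^2d\mu^N_t\to\int|v|^2df_t$. The convergence therefore extends to continuous test functions of quadratic growth. This proves the corollary.

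We turn to Theorem~\ref{t_baire}. Let $\mathcal S$ be the set of continuous subsolutions with energy $E$ and initial value $f_0$. It contains the solution of the free transport equation. For $f\in\mathcal S$, let $\mathcal O_N(f)$ be the open sets of Theorem~\ref{t_main}. Any sequence of states chosen in these sets converges to $f_0$ weakly and in energy, hence in $W_2$. In particular $\mathcal X\neq\emptyset$.

The set
$$
\mathcal U_{f,k}:=\{(Z_N)\in\mathcal X\ :\ Z_N\in\mathcal O_N(f)\text{ for some }N\ge k\}
$$
is open. It is also dense. Indeed, replacing the $N$-th term of a given sequence by an element of $\mathcal O_N(f)$ moves the sequence by a distance that tends to zero as $N\to\infty$. For each $N$, the condition that $Z_N$ be regular also defines an open dense subset of $\mathcal X$.

Intersect all these sets, with $f$ ranging over a countable subset of $\mathcal S$ that is dense for uniform convergence. The intersection is residual. For a sequence in it, the set of uniform limit points of $(\mu^N)$ is closed and contains a dense subset of $\mathcal S$. Hence it contains $\mathcal S$. \qed

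\section{Collision networks}

This section introduces the systems of point particles from which the motions are built.

\subsection{Collisions}

Fix the vector $a:=(1,2,\dots,d)$. A \emph{collision} is a quadruple $\gamma=(v_1,v_2;v_1',v_2')$ of vectors in $\R^d$ such that, with $w:=v_1-v_2$ and $w':=v_1'-v_2'$,
\begin{equation}\label{coll}
v_1+v_2=v_1'+v_2',\qquad|w|=|w'|<\tfrac13,\qquad w\ne w',\qquad a\cdot w>0,\qquad a\cdot w'>0 .
\end{equation}
The four velocities are the vertices of a nondegenerate rectangle, so no three of them are collinear. Put
$$
\bar v:=\frac{v_1+v_2}2,\qquad\omega:=\frac{w'-w}{|w'-w|}.
$$
Then $w\cdot\omega<0<w'\cdot\omega$, and $(v_1',v_2')$ is obtained from $(v_1,v_2)$ by \eqref{law}. Since $|w|=|w'|$, we also have
\begin{equation}\label{perp}
v_1-v_2'=v_1'-v_2=\tfrac12(w+w')\ \perp\ \omega .
\end{equation}

Let $\sigma\le1/8$ be the inverse of an integer, let $K\ge1$ be an integer, and set $\cV:=\sigma\Z^d\cap[-K,K]^d$. Denote by $\mathbf e_i$ the coordinate vectors. Consider the squares with vertices in $\cV$ of the form
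$$
\{v,\ v+\sigma \mathbf e_i,\ v+\sigma \mathbf e_j,\ v+\sigma \mathbf e_i+\sigma \mathbf e_j\}\qquad\text{or}\qquad\{v\pm\sigma \mathbf e_i,\ v\pm\sigma \mathbf e_j\},\qquad i\ne j .
$$
No diagonal of these squares is orthogonal to $a$. Each square therefore defines two collisions, according to which diagonal is incoming. We call these collisions \emph{elementary}. To each of them we associate the function
$$
\hat\gamma:=\mathbf 1_{v_1'}+\mathbf 1_{v_2'}-\mathbf 1_{v_1}-\mathbf 1_{v_2}\in\R^\cV .
$$
The next fact is standard for discrete velocity models; compare \cite{BC}.

\begin{lemma}\label{l_inv}
The convex cone generated by the functions $\hat\gamma$, with $\gamma$ elementary, is the orthogonal complement in $\R^\cV$ of the $d+2$ functions $1$, $v$, $|v|^2$.
\end{lemma}

\begin{proof}
Reversing a collision changes the sign of $\hat\gamma$, so the cone is a linear space. It is orthogonal to $1,v,|v|^2$. Conversely, let $\psi$ be orthogonal to it. By the squares of the first kind, all mixed second differences of $\psi$ vanish, so $\psi(v)=\sum_i\psi_i(v\cdot\mathbf e_i)$. By the squares of the second kind, every second difference of $\psi_i$ equals every second difference of $\psi_j$ for $i\ne j$. Since $d\ge2$, all these differences equal one constant. Hence $\psi$ is a linear combination of $1,v,|v|^2$.
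\end{proof}

\subsection{Networks}

\begin{definition}
A \emph{network} consists of finitely many nodes and edges. A node $c$ carries a point $X_c=(t_c,x_c)\in(0,1)\times\T^d$ and a collision. An edge $e$ is a closed segment of positive duration in $[0,1]\times\T^d$, with direction $V_e=(1,v_e)$. It starts at a node or at time $0$, and ends at a node or at time $1$. At each node exactly two edges end, with velocities $v_1,v_2$, and exactly two start, with velocities $v_1',v_2'$.
\end{definition}

The incidence relations are part of the data. Distinct nodes may occupy the same point, and edges may cross or overlap. An edge is \emph{inner} if both its ends are nodes, and we then write $e:c\to c'$. We write $\bar v_c,\omega_c$ for the vectors associated with the collision at $c$. If $e$ is attached to $c$, we set $\varsigma(c,e)=1$ if its velocity is $v_1$ or $v_1'$, and $\varsigma(c,e)=-1$ otherwise.

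Two edges leaving the same node have relative speed in $(0,1/3)$, so they cannot meet again on the torus before time $1$. Consequently,
\begin{equation}\label{simple}
\text{two distinct edges have at most one node in common.}
\end{equation}

Join $v_1$ to $v_1'$ and $v_2$ to $v_2'$ at each node. The edges then form $n$ paths $\bar x_1,\dots,\bar x_n$ defined on $[0,1]$, the \emph{particles} of the network. They define an empirical measure $\mu^\cN_t$ and an energy $\cE(\cN)$.

We say that piecewise affine paths $x_1,\dots,x_n$ are \emph{$r$-close} to $\cN$ if two conditions hold for each $i$. First, $\dist(x_i,\bar x_i)\le r$ on $[0,1]$. Second, the velocities of $x_i$ and $\bar x_i$ differ by at most $r$, except at times within $r$ of a node of $\bar x_i$.

Suppose that at most $\eta n$ nodes have any given time coordinate, and that $2r$ is smaller than all gaps between distinct node times. Then at each time at most $2\eta n$ particles are exceptional. The empirical measure $\mu_t$ of any $r$-close family thus satisfies
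\begin{equation}\label{close}
\sup_t\|\mu_t-\mu_t^\cN\|_*\le2r+4\eta .
\end{equation}

\subsection{Coverings}\label{s_cover}

Let $\cN$ be a network and $\Gamma$ a group. Assign an element $g_e\in\Gamma$ to each inner edge, and let $\Phi\subset\Gamma$ be finite and nonempty. We define a network $\cN[\Phi]$ as follows.

Its nodes are the pairs $(c,g)$ with $g\in\Phi$, each carrying the point and the collision of $c$. An edge of $\cN$ that is not inner is copied once for each $g\in\Phi$. For an inner edge $e:c\to c'$, we join $(c,g)$ to $(c',g_eg)$ by a copy of $e$ whenever $g$ and $g_eg$ both lie in $\Phi$. This leaves $b_e:=|g_e\Phi\setminus\Phi|$ nodes over $c$, and as many over $c'$, with a missing edge. At the former we attach a copy of $e$ prolonged forward to time $1$. At the latter we attach a copy of $e$ prolonged backward to time $0$.

As a collection of moving points, $\cN[\Phi]$ consists of $|\Phi|$ copies of $\cN$ and, for each inner edge $e$, of $b_e$ free particles on the line through $e$. Recall that solvable groups are amenable, so they satisfy F\o lner's condition \cite{Fo}: the ratio $\sum_eb_e/|\Phi|$ can be made arbitrarily small. In $\Z^k$ this is achieved by large cubes. We have proved the following.

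\begin{lemma}\label{l_cover}
If $\Gamma$ is solvable, then $\Phi$ can be chosen so that $\sup_t\|\mu_t^{\cN[\Phi]}-\mu^\cN_t\|_*$ and $|\cE(\cN[\Phi])-\cE(\cN)|$ are arbitrarily small. If $\Gamma=\Z^k$, the set $\Phi$ can be taken to be a cube. The number of nodes at a given time, divided by the number of particles, is no larger for $\cN[\Phi]$ than for $\cN$.
\end{lemma}

\subsection{Velocities in general position}

With lattice velocities, some crossings are forced by coplanarity. The same phenomenon causes the recollisions in the Broadwell gas \cite{Uc}. To rule it out, call $(e_0,e_1,e_2)$ a \emph{chain} if $e_1:c\to c'$ is an inner edge, $e_0\ne e_1$ is attached to $c$, and $e_2\ne e_1$ is attached to $c'$. The next lemma concerns velocities only, and ignores the positions of the nodes.

\begin{lemma}\label{l_generic}
The velocities of the edges of a network can be replaced by arbitrarily close rational vectors in such a way that they still form a collision at each node, and $V_{e_0},V_{e_1},V_{e_2}$ are linearly independent for every chain.
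\end{lemma}

\begin{proof}
Take as parameters the velocities of the $n$ edges starting at time $0$, and one unit vector $\omega_c$ for each node. Apply \eqref{law} at the nodes in chronological order. This defines all the velocities as polynomial functions on a connected analytic manifold. Rational parameters are dense and give rational velocities. The conditions \eqref{coll} hold near the original parameters. By analyticity, it suffices to show that for each chain the Gram determinant of $V_{e_0},V_{e_1},V_{e_2}$ is nonzero at some point of the manifold.

At a node, the choice $\omega_c\perp w$ leaves the two velocities unchanged, and the choice $\omega_c\parallel w$ exchanges them. We can thus prescribe at each node either pairing of the incoming with the outgoing edges. The pairings divide the edges into $n$ strands, running from time $0$ to time $1$, and each strand carries an arbitrary constant velocity. Since $d\geq2$, it is enough to put $e_0,e_1,e_2$ on three different strands.

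Let $p\ne e_1$ be the other edge starting at $c$, and $p'\ne e_1$ the other edge ending at $c'$. Neither can lie on the strand of $e_1$. Choose the pairings at $c$ and $c'$ so that $e_0$ lies on the strand of $p$ and $e_2$ on the strand of $p'$. By \eqref{simple}, $p\ne p'$. If $p$ and $p'$ lie on the same strand, then $p$ precedes $p'$ and ends at a node different from $c$ and $c'$. Switching the pairing at that node puts $p$ and $p'$ on different strands.
\end{proof}

\section{Proof of the approximation proposition}

Fix $f$, $\delta$ and $\eta$. A network $\cN$ with $n$ particles is called a \emph{model} if
$$
\sup_t\|\mu^\cN_t-f_t^\delta\|_*<\eta,\qquad|\cE(\cN)-E_\delta|<\eta,
$$
and at most $\eta n$ of its nodes have any given time coordinate.

\subsection{Discrete velocities}

For a family of functions $F=(F_v)_{v\in\cV}$ on $[0,1]\times\T^d$, we write $F_t:=\sum_vF_v(t,x)\,dx\otimes\delta_v$.

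\begin{lemma}\label{l_dvm}
For every $\tau>0$ there are a box $\cV$ as above, smooth functions $F_v>0$, and bounded functions $q_\gamma\ge0$ and $S_v$ on $[0,1]\times\T^d$ such that
\begin{equation}\label{dvm}
(\partial_t+v\cdot\nabla)F_v=\sum_{\gamma\text{ elementary}}q_\gamma\,\hat\gamma(v)+S_v\qquad\text{for all }v\in\cV,
\end{equation}
and
\begin{equation}\label{dvm2}
\sup_t\|F_t-f^\delta_t\|_*+\sup_t\Big|\int|v|^2dF_t-2E_\delta\Big|+\sum_{v\in\cV}(1+|v|^2)\sup|S_v|\le C_d\tau .
\end{equation}
\end{lemma}

\begin{proof}
We build $F$ from three pieces. The \emph{residuals} of a family $F$ are the $d+2$ functions
$$
\sum_v\psi(v)(\partial_t+v\cdot\nabla)F_v,\qquad\psi=1,\ v,\ |v|^2 .
$$

\emph{The bulk.} For $v\in\sigma\Z^d\cap[-K_1,K_1]^d$, let $F^1_v$ be the moment of $f^\delta$ against the indicator function of $v+[0,\sigma)^d$. Take $\sigma$ small and $K_1$ large. By \eqref{C1} and dominated convergence, the moments of $F^1$ of order at most two are then $\tau$-close in $C^1$ to those of $f^\delta$. By Chebyshev's inequality we may also assume $\sup_t\|F^1_t-f^\delta_t\|_*\le\tau$.

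\emph{The defect.} By Lemma~\ref{l_nash} we can write $R^\delta+\tau\Id=\sum_kr_k\,k\otimes k$. The sum runs over finitely many $k\in\Z^d\setminus\{0\}$, and the functions $r_k\ge0$ are smooth. For a large integer $L$, let $F^2$ put the density $r_k/(2L^2)$ at each of the velocities $\pm Lk$. Its moments of order zero, one and two are $O(L^{-2})$ in $C^1$, zero, and $R^\delta+\tau\Id$, respectively. By \eqref{sub}, the mass and momentum residuals of $F^1+F^2$ are at most $C_d\tau$ for $L$ large. The energy residual $\mathcal R$ need not be small. However, its spatial mean $\bar{\mathcal R}(t)$ is the time derivative of $\int|v|^2d(F^1+F^2)_t$, so $|\bar{\mathcal R}|\le C_d\tau$ by \eqref{energy}.

\emph{The heat flux.} Let $Q:=-\nabla\Delta^{-1}(\mathcal R-\bar{\mathcal R})$. For a large integer $L'$, let $F^3$ put the density
$$
\frac{\sup|Q|\pm Q_i}{2(L')^3}\qquad\text{at the velocity }\pm L'\mathbf e_i,\qquad i=1,\dots,d.
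$$
Then $\sum_v|v|^2vF^3_v=Q$, while the moments of $F^3$ of order at most two are $O(1/L')$ in $C^1$. For $L'$ large, all residuals of $F^1+F^2+F^3$ are therefore at most $C_d\tau$.

Choose a box $\cV$ containing all the velocities used. Let $F_v$ be $F^1_v+F^2_v+F^3_v$ plus a small positive constant, which does not affect the residuals. The functions $1,v,|v|^2$ are linearly independent on $\{0,\pm\mathbf e_1,\dots,\pm\mathbf e_d\}$. Hence there is a smooth family $S$, supported on these velocities and bounded by $C_d\tau$, whose moments against $1,v,|v|^2$ are the residuals of $F$. This gives \eqref{dvm2}.

By Lemma~\ref{l_inv} and a fixed linear right inverse, $(\partial_t+v\cdot\nabla)F_v-S_v$ is a combination of the $\hat\gamma$ with bounded coefficients. Reversing the collisions with negative coefficients gives \eqref{dvm}.
\end{proof}

\subsection{A model on a lattice}

\begin{lemma}\label{l_model}
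There exists a model $\cN_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l_dvm} with a small $\tau$. Let $h$ be the inverse of a large integer, and put $\Lambda:=(\sigma h\Z^d)/\Z^d$. In this proof the constants in $O(\cdot)$ are independent of $h$.

For $t\in\{0,h,\dots,1-h\}$, $x\in\Lambda$ and $v\in\cV$, take $\lfloor h^{-2}F_v(t,x)\rfloor$ copies of the segment from $(t,x)$ with velocity $v$ and duration $h$. At each site $(t,x)$ with $0<t<1$, place $\lfloor h^{-1}q_\gamma(t,x)\rfloor$ nodes carrying the collision $\gamma$, for every elementary $\gamma$. Attach to each node two arriving and two departing segments with the required velocities, using each segment end at most once. There are enough segments when $h$ is small, because $\min F_v>0$.

By \eqref{dvm} and Taylor's formula, the numbers of unused arriving and departing segments with velocity $v$ at a site differ by at most $h^{-1}\sup|S_v|+O(1)$. Concatenate as many of them as possible in pairs. Prolong the remaining arriving segments to time $1$, and the remaining departing ones back to time $0$. The result is a network $\cN_0$, with $n$ particles, say.

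Give each particle the weight $m:=h^2/|\Lambda|$. The original segments then define a measure within $O(h)$ of $F_t$, uniformly in $t$, both in the norm $\|\cdot\|_*$ and in energy. The prolongations with velocity $v$ have total weight at most
$$
m\,h^{-1}|\Lambda|\big(h^{-1}\sup|S_v|+O(1)\big)=\sup|S_v|+O(h).
$$
By \eqref{dvm2}, the measure $mn\,\mu_t^{\cN_0}$ is within $C_d\tau+O(h)$ of $f^\delta_t$, in norm and in energy. In particular, $|mn-1|\le C_d\tau+O(h)$. Finally, the number of nodes at any one time is $O(|\Lambda|/h)=O(hn)$. Thus $\cN_0$ is a model if first $\tau$ and then $h$ are small enough.
\end{proof}

\subsection{Unfolding the cycles}

Let $\Gamma$ be the free metabelian group with one generator $g_e$ for each inner edge of $\cN_0$. This is the quotient of the free group by its second derived subgroup, so it is solvable. By Lemma~\ref{l_cover} there is a set $\Phi_1\subset\Gamma$ such that $\cN_1:=\cN_0[\Phi_1]$ is a model.

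Next, let $\mathcal I$ be the set of inner edges of $\cN_1$, and assign to each $e\in\mathcal I$ the corresponding basis vector of $\Z^{\mathcal I}$. Again by Lemma~\ref{l_cover}, there is a cube $\Phi_2\subset\Z^{\mathcal I}$ such that $\cN_2:=\cN_1[\Phi_2]$ is a model. From now on $n$ is the number of particles of $\cN_2$.

Set $H:=\R\times a^\perp\subset\R^{1+d}$. For a node $c$ of a network, put
$$
\xi_c(s,y):=a\cdot(y-s\bar v_c),\qquad H_c:=\ker\xi_c .
$$
By \eqref{coll}, for every edge $e$ attached to $c$,
\begin{equation}\label{transv}
\varsigma(c,e)\,\xi_c(V_e)>0 .
\end{equation}
A linear map is called rational if it sends rational vectors to rational vectors.

\begin{lemma}\label{l_skeleton}
An arbitrarily small change of the nodes and edges of $\cN_2$, preserving the incidence relations, gives a network $\cN_3$ with rational velocities and the following properties.
\begin{enumerate}[(i)]
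\item Distinct edges without a common node are disjoint.
\item There are rational isomorphisms $L_c:H\to H_c$ such that $L_{c'}z-L_cz\in\R V_e$ for every inner edge $e:c\to c'$ and every $z\in H$.
\item There are vectors $Y_c\in\R^d$ such that, for every inner edge $e:c\to c'$,
$$
Y_{c'}+\tfrac12\varsigma(c',e)\,\omega_{c'}=Y_c+\tfrac12\varsigma(c,e)\,\omega_c .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The deformation.} Apply Lemma~\ref{l_generic} to $\cN_0$. Give each edge of $\cN_1$ and $\cN_2$ the new velocity of the edge of $\cN_0$ over which it lies. The independence property of chains is inherited by $\cN_1$.

For $e\in\mathcal I$, let $\ell^0_eV^0_e\in\R^{1+d}$ be its old displacement and $V_e$ its new direction. Choose a new duration $\ell_e$ near $\ell_e^0$. Move the node $(c,k)$ of $\cN_2$, where $c$ is a node of $\cN_1$ and $k\in\Phi_2$, to
\begin{equation}\label{place}
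X_{(c,k)}:=X_c+\sum_{e\in\mathcal I}k_e\big(\ell_eV_e-\ell^0_eV^0_e\big).
\end{equation}
The two ends of an inner edge over $e$ now differ by $\ell_eV_e$, so they are joined by a segment with the new velocity. An edge with one node is drawn from that node to time $0$ or $1$. An edge with no node keeps its initial point. Finally, translate each connected component of the graph by its own small vector in space.

This defines $\cN_3$. Since $\Phi_1$ and $\Phi_2$ were fixed beforehand, the whole deformation can be made arbitrarily small.

\medskip
\emph{Proof of (i).} Two edges in different components meet only if the difference of the two translations lies on a certain segment. As $d\ge2$, almost every choice of translations avoids this.

Now let $\tilde e,\tilde e'$ be distinct edges in the same component, without a common node. Let them be attached to $(c,k)$ and $(c',k')$, and lie over the edges $e,e'$ of $\cN_1$. A path in the graph from $(c,k)$ to $(c',k')$ projects to a path from $c$ to $c'$. The projected path traverses each $p\in\mathcal I$ exactly $k_p'-k_p$ times, counted with sign. If $\tilde e$ and $\tilde e'$ meet, then
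\begin{equation}\label{meet}
\sum_{p\in\mathcal I}(k_p'-k_p)\,\ell_pV_p\in\Pi+\big(\{0\}\times\Z^d\big),\qquad\Pi:=\operatorname{span}(V_e,V_{e'}).
\end{equation}
We claim that $V_p\notin\Pi$ for some $p$ with $k_p'\ne k_p$. Given the claim, \eqref{meet} fails for almost every choice of the durations, and (i) follows.

Suppose the claim is false, and consider the edges of $\cN_1$ whose direction lies in $\Pi$. At most two of them are attached to any node, since no three velocities of a collision are collinear. No three of them form a chain. Together with \eqref{simple}, this shows that they form a forest in which each tree has at most two edges.

The vector $k'-k$ is a unit flow from $c$ to $c'$ supported on this forest. Hence $c$ and $c'$ lie in the same tree, and $k'-k$ is the signed indicator of the simple path between them. This tree also contains $e$ and $e'$. There are two cases.

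If $e=e'$, then either $(c,k)=(c',k')$, or these two nodes are joined by a copy of $e$. Either way $\tilde e=\tilde e'$, a contradiction.

If $e\ne e'$, these edges have a common node $c^*$, and the simple path from $c$ to $c'$ passes through it. Let $k^*$ be $k$ plus the signed indicator of the part from $c$ to $c^*$. Each coordinate of $k^*$ equals the corresponding coordinate of $k$ or of $k'$. Since $\Phi_2$ is a cube, $k^*\in\Phi_2$. Then $(c^*,k^*)$ is a common node of $\tilde e$ and $\tilde e'$, again a contradiction.

\medskip
\emph{Proof of (ii).} We work first on $\cN_0$, with the new velocities. The map $J_c(s,y):=(s,y+s\bar v_c)$ is a rational isomorphism from $H$ to $H_c$. For an inner edge $e:c\to c'$, let $\pi_e:H_c\to H_{c'}$ be the projection along $V_e$. It is a rational isomorphism by \eqref{transv}.

All these maps fix $\{0\}\times a^\perp$ pointwise. Hence $A_e:=J_{c'}^{-1}\pi_eJ_c$ belongs to the group of maps
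$$
(s,y)\mapsto(\lambda s,\ y+sb),\qquad\lambda\ne0,\quad b\in a^\perp .
$$
This group is metabelian, because $\{\lambda=1\}$ is an abelian normal subgroup with abelian quotient. Therefore $g_e\mapsto A_e$ extends to a homomorphism $A$ on $\Gamma$.

To each node of $\cN_3$ lying over the node $(c,g)$ of $\cN_1$, assign the map $J_cA(g)$. Along an inner edge we have $J_{c'}A(g_eg)=\pi_eJ_cA(g)$, which is (ii).

\medskip
\emph{Proof of (iii).} For $e:c\to c'$ in $\mathcal I$, put $O_e:=\frac12\varsigma(c,e)\omega_c-\frac12\varsigma(c',e)\omega_{c'}$, computed with the new velocities. Then $Y_{(c,k)}:=\sum_{e\in\mathcal I}k_eO_e$ satisfies (iii).
\end{proof}

\subsection{From points to spheres}

In this subsection $C$ denotes constants that depend only on $\cN_3$ and on the data in Lemma~\ref{l_skeleton}.

For small $\eps>0$ and small $z\in H$ we define a \emph{copy} of $\cN_3$. The centre of the node $c$ in the copy $z$ is
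$$
P_c^z:=X_c+(0,\eps Y_c)+L_cz .
$$
The end of an edge $e$ at $c$ is moved to $P_c^z+\big(0,\frac\eps2\varsigma(c,e)\omega_c\big)$, and its velocity is kept. This is consistent for inner edges by (ii) and (iii). An edge with one node is again drawn up to time $0$ or $1$. An edge with no node is translated in space by the image of $z$ under a fixed isomorphism $H\to\R^d$.

Each copy consists of $n$ continuous paths. At the time of $P^z_c$, two of them have relative position $\eps\omega_c$ and change their velocities according to \eqref{law}.

The set $\mathcal L:=H\cap\Z^{1+d}$ is a lattice of rank $d$ in $H$. For a large constant $B$ and a small radius $\varrho$, put
$$
\mathcal Z:=\{z\in B\eps\mathcal L\ :\ |z|\le\varrho\}.
$$

\begin{lemma}\label{l_cloud}
If $B$ is large enough and $\varrho,\eps$ are small enough, then the copies indexed by any subset of $\mathcal Z$ together form a hard sphere motion with diameter $\eps$.
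\end{lemma}

\begin{proof}
We assign a particle located at a node to its outgoing edge. Suppose that at some time two distinct particles are at distance at most $\eps$. Let them lie on the edge $e$ of the copy $z$ and on the edge $e'$ of the copy $z'$.

Every copy lies within $C(\varrho+\eps)$ of $\cN_3$. By (i), either $e=e'$ or the two edges have a common node. If $e=e'$ has no node, then $z\ne z'$, and the distance is at least $B\eps/C>\eps$, a contradiction. We may therefore fix a node $c$ to which both edges are attached.

Write $\varsigma=\varsigma(c,e)$ and $\varsigma'=\varsigma(c,e')$. Let $\alpha,\alpha'$ be the signed times elapsed since $P^z_c$ and $P_c^{z'}$. They are negative on incoming edges and nonnegative on outgoing ones. Lift both edges to $\R^{1+d}$ from a lift of $X_c$. The difference $D\in\R^d$ of the two positions then satisfies
\begin{equation}\label{diff}
(0,D)=L_c(z-z')+\alpha V_e-\alpha'V_{e'}+\Big(0,\frac\eps2(\varsigma-\varsigma')\omega_c\Big).
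\end{equation}
With $(s,y):=L_c(z-z')$, this reads
\begin{equation}\label{diff2}
D=(y-sv_e)+\alpha'(v_e-v_{e'})+\frac\eps2(\varsigma-\varsigma')\omega_c .
\end{equation}
Since $|v_e-v_{e'}|<1/3$, we have $|D|<1/2$. Thus $|D|$ is the distance on the torus, and $|D|\le\eps$. Note also that
\begin{equation}\label{sep}
|L_c(z-z')|\ge B\eps/C\qquad\text{if }z\ne z'.
\end{equation}

By \eqref{transv}, the edges with velocities $v_1$ and $v_2'$ lie on the side $\xi_c\le0$ of the node. Those with velocities $v_2$ and $v_1'$ lie on the side $\xi_c\ge0$. We distinguish four cases.

\medskip
\emph{Case 1: $z=z'$.} The edges are distinct, and they are both incoming or both outgoing. Up to sign, $D=\eps\omega_c+\alpha w$ with $\alpha<0$, or $D=\eps\omega_c+\alpha w'$ with $\alpha\ge0$. Since $w\cdot\omega_c<0<w'\cdot\omega_c$, the bound $|D|\le\eps$ forces $\alpha=0$. This is the intended collision.

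\medskip
\emph{Case 2: $z\ne z'$ and $e=e'$.} Since $V_e\notin H_c$, identity \eqref{diff} gives $|L_c(z-z')|\le C\eps$. For $B$ large this contradicts \eqref{sep}.

\medskip
\emph{Case 3: $z\ne z'$, and $e,e'$ lie on opposite sides.} Apply $\xi_c$ to \eqref{diff}. The numbers $\xi_c(\alpha V_e)$ and $-\xi_c(\alpha'V_{e'})$ have the same sign, so $|\alpha|+|\alpha'|\le C\eps$. Then \eqref{diff} again gives $|L_c(z-z')|\le C\eps$, which contradicts \eqref{sep}.

\medskip
\emph{Case 4: $z\ne z'$, and $e\ne e'$ lie on the same side.} Here $\varsigma'=-\varsigma$. By \eqref{perp}, the nonzero rational vector $v_e-v_{e'}$ is orthogonal to $\omega_c$. Let $\mathsf P$ be the orthogonal projection onto $(v_e-v_{e'})^\perp$. From \eqref{diff2},
$$
\mathsf PD=\mathsf P(y-sv_e)+\varsigma\eps\omega_c ,
$$
so $|\mathsf P(y-sv_e)|\le2\eps$. The map $z-z'\mapsto\mathsf P(y-sv_e)$ is linear and rational, so it sends $\mathcal L$ onto a discrete group. Hence $\mathsf P(y-sv_e)$ either vanishes or has length at least $B\eps/C$. For $B$ large it must vanish. Then $\mathsf PD=\varsigma\eps\omega_c$, and $|D|\le\eps$ forces $D=\varsigma\eps\omega_c$. The relative velocity is orthogonal to $D$, so this is a grazing contact.

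\medskip
We have shown that all distances are at least $\eps$. Every contact is an intended collision or a grazing contact, and in both cases $D=\varsigma\eps\omega_c$ and $v_e\neq v_{e'}$. By \eqref{diff2}, there is at most one contact for each pair of edge copies, and it occurs within $C(\varrho+\eps)$ of the time $t_c$. In particular there are finitely many contacts, and none at times $0$ or $1$.

It remains to exclude multiple contacts. The two nodes of an inner edge have different times. Hence all contacts of a given sphere at a given time are associated with the same node $c$. If its centre is $x$, the centre of any sphere touching it is $x-\varsigma\eps\omega_c$. There is at most one sphere with that centre.
\end{proof}

\subsection{Conclusion}

Choose $r<\eta/4$ so small that \eqref{close} applies to $\cN_2$. Require also that every family $r$-close to $\cN_2$ has initial energy within $\eta/2$ of $\cE(\cN_2)$. Take the deformation in Lemma~\ref{l_skeleton} small, then fix $B$, and then take $\varrho$ and $\eps$ small. We can thus ensure that Lemma~\ref{l_cloud} applies, that every copy is $r/2$-close to $\cN_2$, and that the node times have moved by at most $r/2$.

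The projection of $\cN_3$ to $\T^d$ is a finite union of segments. Since $d\ge2$, we can fix $n$ distinct points outside it. After decreasing $\varrho$ and $\eps$, spheres at rest at these points touch neither each other nor any copy. We now fix $\varrho$.

For small $\eps$ we have $|\mathcal Z|\ge c_1\eps^{-d}$, with $c_1>0$ independent of $\eps$. Choose $c_0\le c_1$ so small that $N\eps^d\le c_0$ implies all the smallness conditions on $\eps$. Then $|\mathcal Z|\ge N$. Take $\lfloor N/n\rfloor$ copies, and add fewer than $n$ spheres at rest to reach the total $N$. This is a hard sphere motion, and $N^{-1}\sum_i\Var(v_i)$ is bounded independently of $N$ and $\eps$.

By Lemma~\ref{l_stab}, its initial state has an open neighbourhood of regular states with two further properties. Each of the $\lfloor N/n\rfloor$ groups of $n$ spheres stays $r$-close to $\cN_2$, and $N^{-1}\sum_i\Var(v_i)\le C$. Since $\cN_2$ is a model, \eqref{close} gives, after shrinking the neighbourhood,
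$$
\sup_t\|\mu_t-f^\delta_t\|_*\le5\eta+2r+\frac{2n}N,\qquad|\cE-E_\delta|\le\frac{3\eta}2+\frac{C}N,\qquad\cT\le C\eps .
$$
For $N_0$ large and $c_0$ small these bounds imply \eqref{goal}. Proposition~\ref{p_approx} is proved. \qed

\appendix
\section{Auxiliary lemmas}

The first lemma is the continuity of the dynamics at binary contacts, including grazing ones.

\begin{lemma}\label{l_stab}
Fix $N$, $\eps$, a hard sphere motion $(\bar x_i,\bar v_i)$ and $r>0$. Every initial state close enough to that of the given motion is regular. Its motion satisfies $\dist(x_i,\bar x_i)\le r$ and $\Var(v_i)\le\Var(\bar v_i)+r$. Moreover, $|v_i-\bar v_i|\le r$ except within $r$ of the jump times of $\bar v_i$.
\end{lemma}

\begin{proof}
Free motion depends continuously on the data, so it suffices to cross one contact time $t^*$. Choose a short interval $[t^*-\tau,t^*+\tau]$, with $\tau<r$, containing no other contact time. On this interval the pairs that do not touch at $t^*$ stay at distance greater than $\eps$, with a positive margin. The touching pairs are disjoint. Their relative velocities are nonzero, since there are only finitely many contact times.

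Given a nearby state at time $t^*-\tau$, evolve each touching pair as an isolated two-body system, and the other spheres freely. On a short interval two isolated spheres collide at most once. If the reference contact is not grazing, the time and the normal of the collision depend continuously on the data. If it is grazing, then either no collision occurs, or the jump $|(v_i-v_j)\cdot\omega|$ tends to zero as the data approach the reference ones.

In both cases the positions stay uniformly close to the reference ones, so no other contact appears. The evolution just defined is therefore the true one. Its state at time $t^*+\tau$ and its velocity jumps converge to those of the reference motion.
\end{proof}

The next decomposition goes back to Nash; see also \cite{DanSz}.

\begin{lemma}\label{l_nash}
Let $A$ be a smooth field of positive definite symmetric matrices on $[0,1]\times\T^d$. Then $A=\sum_kr_k\,k\otimes k$ for finitely many $k\in\Z^d\setminus\{0\}$ and smooth functions $r_k\ge0$.
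\end{lemma}

\begin{proof}
The convex cone generated by the matrices $k\otimes k$ is dense in the positive semidefinite cone, so it contains every positive definite matrix. Fix finitely many matrices $k\otimes k$ that span the symmetric matrices, and subtract a small multiple of their sum from a given value of $A$. This shows that the value is a combination, with strictly positive coefficients, of a finite spanning family. The decomposition extends affinely to nearby matrices. A partition of unity concludes the proof.
\end{proof}

In the whole space, a bound of order $N^2$ on the total variation of the velocities is due to Serre \cite{Se}. On the torus we use an interaction functional of Morawetz type.

\begin{lemma}\label{l_transfer}
There are $c_d,C_d>0$ such that every hard sphere motion with $N\eps\le c_d$ satisfies $\cT\le C_dN\eps\,(1+\cE)$.
\end{lemma}

\begin{proof}
Let $b$ be an even $\Z^d$-periodic function on $\R^d$, smooth outside $\Z^d$ and equal to $|x|$ for $|x|\le1/4$. Then $\nabla^2b\ge-C_0\Id$ in the sense of distributions. Set
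$$
I:=\sum_{i<j}(v_i-v_j)\cdot\nabla b(x_i-x_j).
$$
We have $|I|\le CN^2\sqrt{\cE}$, and $I'\ge-CN^2\cE$ between contacts.

At a collision between spheres $i$ and $j$, their velocities jump by $\beta\omega$ and $-\beta\omega$, with $\beta\ge0$. Since $x_i-x_j=\eps\omega$, the corresponding jump of $I$ is
$$
2\beta+\beta\sum_{k\ne i,j}\omega\cdot\big(\nabla b(x_i-x_k)-\nabla b(x_j-x_k)\big)\ge(2-C_0N\eps)\beta .
$$
If $C_0N\eps\le1$, summing over the collisions gives $\sum\beta\le CN^2(1+\cE)$. Since $\cT=2\eps N^{-1}\sum\beta$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} R.~K. Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BC} A.~V. Bobylev and C. Cercignani, \emph{Discrete velocity models without nonphysical invariants}, J. Stat. Phys. \textbf{97} (1999), 677--686.

\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, \emph{Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations}, Ann. of Math. \textbf{198} (2023), 1047--1201.

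\bibitem{BI} D. Burago and S. Ivanov, \emph{Examples of exponentially many collisions in a hard ball system}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 2754--2769.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The mathematical theory of dilute gases}, Springer, New York, 1994.

\bibitem{CDK} E. Chiodaroli, C. De Lellis and O. Kreml, \emph{Global ill-posedness of the isentropic system of gas dynamics}, Comm. Pure Appl. Math. \textbf{68} (2015), 1157--1190.

\bibitem{CDS} M. Colombo, L. De Rosa and M. Sorella, \emph{Typicality results for weak solutions of the incompressible Navier--Stokes equations}, ESAIM Control Optim. Calc. Var. \textbf{28} (2022).

\bibitem{DanSz} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.

\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 225--260.

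\bibitem{DHM1} Y. Deng, Z. Hani and X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.

\bibitem{DHM2} Y. Deng, Z. Hani and X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. \textbf{130} (1989), 321--366.

\bibitem{FKKM} E. Feireisl, C. Klingenberg, O. Kreml and S. Markfelder, \emph{On oscillatory solutions to the complete Euler system}, J. Differential Equations \textbf{269} (2020), 1521--1543.

\bibitem{FKM} J. F\'ejoz, A. Knauf and R. Montgomery, \emph{Lagrangian relations and linear point billiards}, Nonlinearity \textbf{30} (2017), 1326--1355.

\bibitem{Fo} E. F\o lner, \emph{On groups with full Banach mean value}, Math. Scand. \textbf{3} (1955), 243--254.

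\bibitem{FT} E. Fredkin and T. Toffoli, \emph{Conservative logic}, Internat. J. Theoret. Phys. \textbf{21} (1982), 219--253.

\bibitem{GST} I. Gallagher, L. Saint-Raymond and B. Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, European Mathematical Society, Z\"urich, 2013.

\bibitem{HPP} J. Hardy, Y. Pomeau and O. de Pazzis, \emph{Time evolution of a two-dimensional model system. I}, J. Math. Phys. \textbf{14} (1973), 1746--1759.

\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018), 871--963.

\bibitem{KS} M. Kotani and T. Sunada, \emph{Standard realizations of crystal lattices via harmonic maps}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1--20.

\bibitem{La} O.~E. Lanford III, \emph{Time evolution of large classical systems}, Lecture Notes in Phys. \textbf{38}, Springer, 1975, 1--111.

\bibitem{LM} P.-L. Lions and N. Masmoudi, \emph{From the Boltzmann equations to the equations of incompressible fluid mechanics, I, II}, Arch. Ration. Mech. Anal. \textbf{158} (2001), 173--193, 195--211.

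\bibitem{OVY} S. Olla, S.~R.~S. Varadhan and H.-T. Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. \textbf{155} (1993), 523--560.

\bibitem{Se} D. Serre, \emph{Hard spheres dynamics: weak vs strong collisions}, Arch. Ration. Mech. Anal. \textbf{240} (2021), 243--264.

\bibitem{Uc} K. Uchiyama, \emph{On the Boltzmann--Grad limit for the Broadwell model of the Boltzmann equation}, J. Stat. Phys. \textbf{52} (1988), 331--355.

\end{thebibliography}

\end{document}
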